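\documentclass{amsart}

\usepackage{amssymb}
\usepackage{microtype}
\usepackage{fullpage}
\usepackage[colorlinks=true,citecolor=blue,linkcolor=blue]{hyperref}

\renewcommand{\leq}{\leqslant}
\renewcommand{\geq}{\geqslant}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\PGL}{\mathrm{PGL}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\OO}{\mathrm{O}}
\newcommand{\eps}{\varepsilon}
\newcommand{\bs}{\backslash}
\newcommand{\Nc}{\mathcal{N}}
\newcommand{\Pc}{\mathcal{P}}
\newcommand{\Bc}{\mathcal{B}}
\newcommand{\sA}{\mathsf{A}}
\newcommand{\sB}{\mathsf{B}}
\newcommand{\sC}{\mathsf{C}}
\newcommand{\sD}{\mathsf{D}}
\newcommand{\sE}{\mathsf{E}}
\newcommand{\sG}{\mathsf{G}}
\newcommand{\sK}{\mathsf{K}}
\newcommand{\sR}{\mathsf{R}}
\newcommand{\sT}{\mathsf{T}}
\newcommand{\sU}{\mathsf{U}}
\newcommand{\sX}{\mathsf{X}}
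\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator*{\res}{res}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\theoremstyle{remark}
\newtheorem*{remarks}{Remarks}

\begin{document}

\title{On the adjoint $L$-value of $\GL(n)$ cusp forms}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We bound from below the residue $L(1,\phi,\Ad)$ of the Rankin--Selberg $L$-function of a spherical Hecke--Maa{\ss} cusp form $\phi$ for $\GL_n(\ZZ)$. In terms of the Laplace eigenvalue we obtain, unconditionally and effectively,
\[L(1,\phi,\Ad)\gg_{n,\eps}\lambda_\phi^{-\kappa_n-\eps},\qquad \kappa_n=\frac{n(n-1)-\lfloor n^2/4\rfloor}{4}.\]
This improves on Brumley's exponent $(n-1)^2/4$ for every $n\geq4$. For Langlands parameters in generic position, it lowers the exponent of the conductor from the baseline $1/2$ to $3/8$ in every rank. The main ingredient is an upper bound for the $L^2$-mass of $\phi$ in the cusp.
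\end{abstract}

\maketitle

\section{Introduction}

Many problems in analytic number theory come down to showing that an $L$-function is not too small at $s=1$. The prototype is a real primitive character $\chi$ of conductor $q$. Here the class number formula gives $L(1,\chi)\gg q^{-1/2}$, and the inverse square root of the conductor is the natural baseline for lower bounds of this kind. For a Hecke cusp form $\phi$ on $\GL(n)$, a comparable role is played by the residue
\[L(1,\phi,\Ad)=\res_{s=1}L(s,\phi\times\tilde\phi).\]
It measures the mean square of the Hecke eigenvalues, and it controls how close to $1$ a real zero of $L(s,\phi\times\tilde\phi)$ can lie. It also relates the first Fourier coefficient of $\phi$ to the $L^2$-norm. Its reciprocal therefore appears in the Kuznetsov formula, and in estimates for $L^2$-normalized forms that are derived from the Fourier expansion.

We fix $n\geq2$ and let $\phi$ be a spherical vector in an everywhere unramified cuspidal representation of $\PGL_n$ over $\QQ$, briefly a \emph{Hecke--Maa{\ss} cusp form}. Let $\lambda_\phi$ be its Laplace eigenvalue and $\mu_1,\dots,\mu_n$ its archimedean Langlands parameters. The analytic conductor of $L(s,\phi\times\tilde\phi)$ is
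\begin{equation}\label{conductor}
C_\phi:=\prod_{i,l=1}^n\bigl(1+|\mu_i-\mu_l|\bigr)\ll\lambda_\phi^{n(n-1)/2}.
\end{equation}
The two sides have the same order of magnitude when the parameters are in \emph{generic position}, that is, when $|\mu_i-\mu_l|\gg\lambda_\phi^{1/2}$ for all $i\neq l$. One expects that
\begin{equation}\label{expected}
\lambda_\phi^{-\eps}\ll_\eps L(1,\phi,\Ad)\ll_\eps\lambda_\phi^{\eps}.
\end{equation}
The upper bound is a theorem of Li~\cite{Li}. The lower bound was proved for $n=2$ by Hoffstein and Lockhart~\cite{HL}, who relied on the adjoint lift to $\GL(3)$. Recently Thorner~\cite{Th}, extending work with Harcos~\cite{HT}, obtained ineffective lower bounds of this strength for all standard $L$-functions, and for Rankin--Selberg $L$-functions with one factor fixed. For $n=3$, an adjoint lift to $\GL(8)$ has also become available \cite{Ga,Tw}.

For $n\geq4$ no general adjoint lift is known, and since both factors of $\phi\times\tilde\phi$ vary, the results of \cite{HT,Th} do not apply. To our knowledge, the strongest general lower bound in the literature is still the one stated by Brumley~\cite[Thm.~3]{Br} in 2006:
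\begin{equation}\label{brumley}
L(1,\phi,\Ad)\gg_\eps C_\phi^{-\frac12+\frac1{2n}-\eps},\qquad\text{hence}\qquad L(1,\phi,\Ad)\gg_\eps\lambda_\phi^{-(n-1)^2/4-\eps}.
\end{equation}
The saving over the baseline comes from the Dirichlet coefficients at perfect $n$-th powers, and its exponent tends to zero as $n$ grows.

The question we address is whether one can save a power of the conductor that does not depend on the rank. We show that one can, by studying where the mass of $\phi$ lies. We regard $\phi$ as a rotation-invariant function on
\[X:=\GL_n(\ZZ)\RR_{>0}\bs\GL_n(\RR),\]
the space of lattices $\Lambda=\ZZ^ng$ up to scaling, equipped with its invariant probability measure. We write $|M|$ for the covolume of a lattice $M$ in its real span, with $|\{0\}|=1$. The height of $\Lambda$ in the cusp is measured by the function of Eskin--Margulis--Mozes~\cite{EMM},
\[\alpha(\Lambda):=\max_{M\subseteq\Lambda}\frac{|\Lambda|^{(\rk M)/n}}{|M|}\geq1,\]
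where $M$ runs through the primitive sublattices of all ranks. We prove the following three results.

\begin{theorem}\label{thm1}
For every $L^2$-normalized Hecke--Maa{\ss} cusp form $\phi$ on $X$ and every $\eps>0$,
\begin{equation}\label{thm1bound}
\int_X\alpha(\Lambda)\,|\phi(\Lambda)|^2\,d\Lambda\ll_{n,\eps}\lambda_\phi^\eps.
\end{equation}
\end{theorem}

\begin{theorem}\label{thm2}
For every Hecke--Maa{\ss} cusp form $\phi$ on $X$, every integer $0\leq k\leq n$ and every $\eps>0$,
\begin{equation}\label{thm2bound}
L(1,\phi,\Ad)\gg_{n,\eps}C_\phi^{-\frac12+\frac k{2n}}\,\lambda_\phi^{-\frac{k(k-1)}4-\eps}.
\end{equation}
\end{theorem}

\begin{theorem}\label{thm3}
Put $\kappa_n:=\bigl(n(n-1)-\lfloor n^2/4\rfloor\bigr)/4$. For every Hecke--Maa{\ss} cusp form $\phi$ on $X$ and every $\eps>0$,
\begin{equation}\label{thm3bound}
L(1,\phi,\Ad)\gg_{n,\eps}\lambda_\phi^{-\kappa_n-\eps},
\end{equation}
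and every real zero $\beta$ of $L(s,\phi\times\tilde\phi)$ satisfies $1-\beta\gg_{n,\eps}\lambda_\phi^{-\kappa_n-\eps}$. If the Langlands parameters are in generic position, then
\begin{equation}\label{generic}
L(1,\phi,\Ad)\gg C_\phi^{-3/8}.
\end{equation}
\end{theorem}

\begin{remarks}
All implied constants are effective, and $\phi$ need not be tempered at any place. The proofs do not use \eqref{brumley}, which is recovered as the case $k=1$ of \eqref{thm2bound}. For $n=4,5,6$ we have $\kappa_n=2,\,7/2,\,21/4$, against $9/4,\,4,\,25/4$ in \eqref{brumley}. For large $n$, the leading term $n^2/4$ is replaced by $3n^2/16$. The lower bound in \eqref{expected} remains open for $n\geq4$, and we do not treat ramified representations.

For $n=2$ we have $\alpha=\max(1,\sqrt y)$ on the usual fundamental domain. In this case Soundararajan~\cite{So} showed that the mass of $\phi$ in the region $y\geq y_0$ is $O(y_0^{-1/2}\log(ey_0))$. Theorem~\ref{thm1} extends this rate of decay to all ranks, at the price of the factor $\lambda_\phi^\eps$. Because of that factor, it says nothing about escape of mass at bounded height.
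\end{remarks}

The passage from Theorem~\ref{thm1} to Theorem~\ref{thm2} rests on an observation of Brumley and Templier~\cite{BT}: by Stade's formula, the Whittaker function is concentrated very high in the cusp. In generic position, the first term of the Fourier--Whittaker expansion puts mass of order $C_\phi^{-1/2}/L(1,\phi,\Ad)$ on lattices with $\alpha\gg C_\phi^{1/8}$. Comparing this with \eqref{thm1bound} gives \eqref{generic}.

Theorem~\ref{thm1} is proved by amplification. As in \cite{So}, and in the work of de Faveri and Shem-Tov~\cite{FS} on hyperbolic $4$-manifolds, we use the Hecke relations at a prime $p$ to move mass to Fourier frequencies divisible by $p$, and we use that a frequency has few large prime factors. In higher rank there are two difficulties. First, a truncation of $\phi$ has degenerate Fourier coefficients of every type, and the projections that separate these types do not respect the truncation. We get around this in Lemma~\ref{lem:key}, which builds the amplifier from iterated commutators. These do not see the degenerate directions, and the resulting amplifier lowers the height by a factor of at most $p$. Second, a truncation of $\phi$ has components in the residual spectrum, where the Hecke operators are very large. We remove them by a fixed Hecke operator at the prime $2$, in the spirit of Lindenstrauss and Venkatesh~\cite{LV}. As in Blomer--Harcos--Maga~\cite{BHM1}, Li's bound stands in for the Ramanujan conjecture, and lattice points are counted uniformly in the height.

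\section{Lattices and Hecke operators}

From now on $\|\phi\|=1$, all norms of functions are $L^2$-norms, and implied constants may depend on $n$ and $\eps$. We put
\[T:=\max(2,|\mu_1|,\dots,|\mu_n|)\asymp\lambda_\phi^{1/2}.\]
By Luo--Rudnick--Sarnak~\cite{LRS}, the Langlands parameters and the Satake parameters $z_1,\dots,z_n$ at any prime $p$ satisfy
\begin{equation}\label{LRS}
|\Re\mu_i|\leq\theta,\qquad p^{-\theta}\leq|z_i|\leq p^\theta,\qquad\theta:=\frac12-\frac1{n^2+1}.
\end{equation}

For a lattice $V\subset\RR^n$ of rank $r$, we denote by $V^*$ its dual and by $m_1(V)\leq\dots\leq m_r(V)$ its successive minima. We need the following standard facts (cf.\ \cite[Ch.~VIII]{Ca}):
\begin{equation}\label{minima}
|V|\leq\prod_i m_i(V)\ll|V|,\qquad m_r(V)m_1(V^*)\asymp1,\qquad\#\{v\in V:\|v\|\leq R\}\ll\prod_i\max\left(1,\frac R{m_i(V)}\right).
\end{equation}

Fix $1\leq j\leq n-1$. Let $Y=Y_j$ be the space of pairs $(\Lambda,M)$ up to scaling, where $M\subset\Lambda$ is a primitive sublattice of rank $j$. This is a covering of $X$. We give it the pull-back measure, and we denote the pull-back of $\phi$ by the same letter. We write $Q\cong\Lambda/M$ for the orthogonal projection of $\Lambda$ to $M^\perp$, and we put
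\[d(\Lambda,M):=\frac{|M|}{|\Lambda|^{j/n}}=|M|^{1-j/n}|Q|^{-j/n},\qquad\gamma(\Lambda,M):=\frac{m_1(Q)}{m_j(M)}.\]
Both functions depend only on $(M,Q)$. Following \cite{EMM}, we also introduce for $b\geq1$ the weighted height
\begin{equation}\label{alphab}
\alpha_b(\Lambda):=\max_{M\subseteq\Lambda}\frac{b^{-(\rk M)(n-\rk M)}}{d(\Lambda,M)}\geq b^{-n^2/4}\alpha(\Lambda),
\end{equation}
where $M$ runs through the primitive sublattices of all ranks.

\begin{lemma}\label{lem:reduction}
The subset $\{\gamma>1\}$ of $Y$ injects into $X$. If $\alpha_b(\Lambda)>1$ and the maximum in \eqref{alphab} is attained at $M$, then $0<\rk M<n$ and $\gamma(\Lambda,M)\gg b^2$.
\end{lemma}

\begin{proof}
Let $M\neq M'$ be primitive sublattices of $\Lambda$ of rank $j$. Some vector of $M$ of length at most $m_j(M)$ lies outside $M'$, so that $m_1(Q')\leq m_j(M)$. By symmetry $m_1(Q)\leq m_j(M')$, whence $\gamma(\Lambda,M)\gamma(\Lambda,M')\leq1$. This proves the first claim.

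For the second claim, note that the ranks $0$ and $n$ contribute $1$ to \eqref{alphab}. Let $j=\rk M$. Then $\Lambda$ has primitive sublattices of ranks $j+1$ and $j-1$ with covolumes $|M|m_1(Q)$ and $|M|m_1(M^*)$, respectively. The second difference of $j\mapsto j(n-j)$ equals $-2$, so the maximality of $M$ gives $m_1(Q)m_1(M^*)\geq b^2$. The claim now follows from \eqref{minima}.
\end{proof}

The Hecke operator at $p$ acts on functions on $Y$ by
\begin{equation}\label{Tp}
\sT_pF(\Lambda,M):=p^{-(n-1)/2}\sum_{[\Lambda:\Lambda']=p}F(\Lambda',M\cap\Lambda'),
\end{equation}
and on functions on $X$ by the same formula without $M$. We have $\sT_p\phi=a_p\phi$ and $\sT_p^*\phi=\overline{a_p}\phi$ for some $a_p\in\CC$. Adelically, Hecke operators and archimedean convolutions act on the right. Hence they commute with summation over the fibres of $Y\to X$, and with taking the constant term along the parabolic subgroup that stabilizes $M$.

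Let $\nabla^AF$ be the vector of all right derivatives of $F$ of order $A$ with respect to a fixed basis of $\mathfrak{sl}_n(\RR)$. Let $\sK$ be right convolution by a smooth probability density on $\SL_n(\RR)$, obtained by rescaling a fixed bump function to the $c/T$-neighborhood of the identity. We take it invariant under inversion and under conjugation by $\OO_n(\RR)$. Then $\sK$ is self-adjoint, it preserves rotation-invariant functions, and
\begin{equation}\label{smoothing}
\|\nabla^A\sK F\|\ll_AT^A\|F\|.
\end{equation}
By Harish-Chandra's integral formula, the spherical function with parameter $\mu$ equals $1+O(c)$ on the support of the kernel. We fix $c$ so small that the eigenvalue of $\sK$ on $\phi$ is at least $1/2$. In particular, $\|\nabla^A\phi\|\ll_AT^A$.

\begin{lemma}\label{lem:spectral}
There is a self-adjoint Hecke operator $\sR$ at the prime $2$, depending only on $n$, whose eigenvalue on $\phi$ has absolute value $\asymp1$, and which has the following property. If $F$ is a smooth, compactly supported, rotation-invariant function on $X$, then for $P\geq1$ and $0<\eps<1$,
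\[\sum_{p\leq2P}\|\sT_p\sR F\|^2\ll P^{1+\eps}\|F\|^{2-\eps}\bigl(\|F\|+\|\nabla F\|\bigr)^{\eps}.\]
Moreover, $\sum_{p\leq2P}|a_p|^2\ll P^{1+\eps}T^\eps$.
\end{lemma}

\begin{proof}
Let $\sigma$ be an everywhere unramified unitary cuspidal representation of $\GL_m$ with $m\leq n$. By \cite[Thm.~2]{Li} (see also \cite[Lemma~3.2]{HT}), we have $L(1+\eps,\sigma\times\tilde\sigma)\ll_{\eps,\eta}C(\sigma\times\tilde\sigma)^\eta$ for every $\eta>0$, where $C(\cdot)$ is the analytic conductor. The Dirichlet coefficients are nonnegative, and the $p$-th one is $|a_\sigma(p)|^2$. Therefore
\begin{equation}\label{Li}
\sum_{p\leq2P}|a_\sigma(p)|^2\ll_{\eps,\eta}P^{1+\eps}C(\sigma\times\tilde\sigma)^\eta,
\end{equation}
which includes the last claim.

Let $\sR$ be the operator with Satake transform $\prod_{i\neq l}\bigl(1-z_i/(2z_l)\bigr)$ at $2$. It is self-adjoint, and its eigenvalue on $\phi$ has the stated size by \eqref{LRS}. By Langlands' spectral decomposition \cite{MW2}, the rotation-invariant part of $L^2(X)$ is a direct integral of spherical vectors in representations unitarily induced from the discrete spectrum of Levi subgroups. If one of the inducing representations is not cuspidal, then by the M{\oe}glin--Waldspurger classification \cite{MW1}, two of the Satake parameters at $2$ have ratio $2$, and $\sR$ acts by zero.

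In the remaining cases, $\sR$ acts by a bounded scalar, and $\sT_p$ acts by a sum of at most $n$ numbers $a_\sigma(p)$ with $\sigma$ as above. The conductors $C(\sigma\times\tilde\sigma)$ are polynomially bounded in terms of the eigenvalue of the nonnegative Laplacian $\Delta$. By \eqref{Li}, the sum in question is therefore $\ll P^{1+\eps}\langle(1+\Delta)^{\eps/2}F,F\rangle$, and H\"older's inequality finishes the proof.
\end{proof}

\section{An iterated Fourier expansion}

We need a Fourier expansion that applies to all of $L^2(Y)$. Consider a flag $\Lambda_0\subsetneq\Lambda_1\subsetneq\dots\subsetneq\Lambda_{s+1}=\Lambda$ of primitive sublattices with $\Lambda_s=M$, where $\Lambda_0=\{0\}$ is allowed. Put $V_0:=\Lambda_0$, and for $i\geq1$ let $V_i\cong\Lambda_i/\Lambda_{i-1}$ be the orthogonal projection of $\Lambda_i$ to $\Lambda_{i-1}^\perp$. Thus $V=(V_0,\dots,V_{s+1})$ is a tuple of mutually orthogonal lattices, of ranks $n_i$ say, and $V_{s+1}=Q$.

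Let $N$ be the group of linear maps $u=1+\sum_{i<l}u_{il}$ of $\RR^n$ with $u_{il}\in\Hom(\RR V_l,\RR V_i)$. Let $N_V\subset N$ be the stabilizer of $\bigoplus V_i$. The flagged lattices with a given $V$ are the lattices $u(\bigoplus V_i)$ with $u\in N/N_V$, and we call them the \emph{fibre} over $V$. By the Iwasawa decomposition, the measure on flagged lattices pulled back from $X$ equals
\[\delta(V)\,du\,dV,\qquad\delta(V):=\prod_{i<l}|V_i|^{n_l}|V_l|^{-n_i}.\]
Here $du$ is the invariant probability measure on the fibre. The measure $dV$ lives on tuples up to a common scaling, it is rotation-invariant, and for fixed spans $\RR V_i$ it is invariant under $\prod_i\GL(\RR V_i)$.

A tuple $\xi=(\xi_0,\dots,\xi_s)$ with $\xi_i\in\Hom(V_i,V_{i+1})$ defines the character $\psi_\xi(u):=e\bigl(\sum_i\tr(\xi_iu_{i,i+1})\bigr)$ of $N$, which is trivial on $N_V$. For a function $F$ on $Y$, we put
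\begin{equation}\label{Fhat}
\hat F(V,\xi):=\delta(V)^{1/2}\int_{N/N_V}F\Bigl(u\bigoplus_{i\leq s+1}V_i,\ u\bigoplus_{i\leq s}V_i\Bigr)\,\overline{\psi_\xi(u)}\,du.
\end{equation}
We call $x=(V,\xi)$ a \emph{prechain} of length $s$ if $\xi_1,\dots,\xi_s$ are injective, and a \emph{chain} if in addition $\xi_0=0$. Prechains carry the product of $dV$ with the counting measure in $\xi$.

\begin{lemma}\label{lem:parseval}
The map $F\mapsto\hat F$ is unitary from $L^2(Y)$ onto the $L^2$-space of the set of all chains.
\end{lemma}

\begin{proof}
For $s=0$ the fibres are tori, and \eqref{Fhat} is the usual Fourier transform. It maps $L^2(Y)$ unitarily onto the $L^2$-space of the prechains of length $0$.

Now consider a prechain of length $s$ with $\xi_0\neq0$. Let $V_0':=\ker\xi_0$, let $V_1'$ be the projection of $V_0$ orthogonal to $V_0'$, and let $\xi_1':V_1'\to V_1$ be the injection induced by $\xi_0$. The pairs $(V_0,\xi_0)$ that give rise to a fixed triple $(V_0',V_1',\xi_1')$ form the torus $\Hom(V_1',\RR V_0'/V_0')$. Its characters are indexed by $\xi_0'\in\Hom(V_0',V_1')$. By Fubini's theorem and the identity
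\[\delta(V_0',V_1',V_1,\dots,V_{s+1})=\delta(V)\,\delta(V_0',V_1'),\]
the unitary Fourier transform along these tori takes $\hat F$ on the prechains of length $s$ with $\xi_0\neq0$ to $\hat F$ on all prechains of length $s+1$. We repeat this step, each time setting aside the part with $\xi_0=0$. The process terminates because the rank of $V_0$ decreases.
\end{proof}

The chains of length $0$ carry the constant term of $F$. Let $L^2_0(Y)$ be the subspace on which this term vanishes. From now on all chains have length $s\geq1$, and we identify $F\in L^2_0(Y)$ with $\hat F$. For a chain $x$ and $1\leq i\leq s$, we put
\[J_i:=\xi_s\cdots\xi_i(V_i),\qquad S_i:=Q\cap\QQ J_i,\qquad\Nc(x):=\prod_{i=1}^s[S_i:J_i],\qquad\rho(x):=n_1+\dots+n_s.\]
Then $J_1\subseteq\dots\subseteq J_s\subseteq Q$ and $1\leq\rho\leq j$. The positive integer $\Nc$ plays the role of the frequency in the classical Fourier expansion. The next lemma shows that it is essentially of polynomial size.

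\begin{lemma}\label{lem:frequency}
There is a constant $c_n$ with the following property. Let $F\in L^2_0(Y)$ be smooth and supported on pairs which, when scaled so that $|\Lambda|=1$, satisfy $|M|\leq T$ and $m_1(\Lambda)\geq T^{-2n^2}$. Then the restriction of $\hat F$ to $\{\Nc>T^{c_n}\}$ has norm $\ll T^{-3}\|\nabla F\|$.
\end{lemma}

\begin{proof}
Integration by parts along $N$ in \eqref{Fhat} gives $\|\xi_i\|\,|\hat F|\ll|\widehat{\nabla F}|$. By Lemma~\ref{lem:parseval}, we may therefore discard the chains on which some $\|\xi_i\|$ exceeds $T^3$.

Let $x$ be one of the remaining chains with $\hat F(x)\neq0$. Its fibre contains a flag with $(\Lambda,\Lambda_s)$ in the support of $F$. We scale it so that $|\Lambda|=1$. By \eqref{minima}, every sublattice of $\Lambda$ has covolume $\gg T^{-2n^3}$. For $1\leq i\leq s$, let $e_i$ be the order of the torsion subgroup of $V_{i+1}/\xi_iV_i$. The preimage of this subgroup in $\Lambda_{i+1}$ has covolume
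\[\frac{|\Lambda_i|\,|\xi_iV_i|}{e_i}\leq\frac{T^{3n}|\Lambda_i|^2}{e_i|\Lambda_{i-1}|}.\]
Hence $e_i|\Lambda_{i-1}|\leq T^{O(1)}|\Lambda_i|^2$. Starting from $|\Lambda_s|\leq T$, downward induction gives $|\Lambda_i|\leq T^{O(1)}$ for all $i\leq s$. Since also $|\Lambda_{i-1}|\gg T^{-2n^3}$, we get $e_i\leq T^{O(1)}$. Finally, $Q/J_i$ has a filtration with quotients $V_{l+1}/\xi_lV_l$ for $i\leq l\leq s$. Thus $[S_i:J_i]\leq e_i\cdots e_s$, and $\Nc(x)\leq T^{O(1)}$.
\end{proof}

We turn to the action of $\sT_p$. For $0\leq i\leq s+1$ and a function $f$ on chains, let
\[\sT^{(i)}f(x):=p^{-(n_i-1)/2}\sum_{x'}f(x').\]
Here $x'$ runs through the chains obtained from $x$ by replacing $V_i$ with a sublattice $V_i'$ of index $p$, while the real linear maps $\xi_l$ are kept. For $i\geq1$, this requires $V_i'\supseteq\xi_{i-1}V_{i-1}$. By the invariance of $dV$, the adjoint of $\sT^{(i)}$ is the analogous sum over the chains obtained by enlarging $V_i$. Let $\sT_p'$ be the part of \eqref{Tp} that comes from the sublattices $\Lambda'\not\supseteq M$.

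\begin{lemma}\label{lem:hecke}
On chains of length $s$, we have $\sT_p'=\sT^{(0)}+\dots+\sT^{(s)}$ and $\sT_p=\sT_p'+\sT^{(s+1)}$.
\end{lemma}

\begin{proof}
A sublattice of index $p$ in $\bigoplus V_l$ inherits a flag. Its tuple $V'$ differs from $V$ in one entry $V_i'$, which has index $p$ in $V_i$, and the sublattice contains $\bigoplus_{l\leq s}V_l$ exactly when $i=s+1$. Write $n_+:=\sum_{l>i}n_l$ and $n_-:=\sum_{l<i}n_l$. For a given $V'$ there are $p^{n_+}$ such sublattices, and they form the $N_V$-orbit of $\bigoplus V_l'$.

Their contribution to $\widehat{\sT_pF}(V,\xi)$ is therefore $p^{n_+-(n-1)/2}\delta(V)^{1/2}$ times the mean value of $F(u\bigoplus V_l')\overline{\psi_\xi(u)}$ over $N/(N_V\cap N_{V'})$. This mean value vanishes unless $\psi_\xi$ is trivial on $N_{V'}$, that is, unless $(V',\xi)$ is a chain. In that case it equals $\delta(V')^{-1/2}\hat F(V',\xi)$. Since $\delta(V')=p^{n_+-n_-}\delta(V)$, the total coefficient is $p^{-(n_i-1)/2}$.
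\end{proof}

\section{A commutator identity}

In this section we fix a prime $p$, and all estimates are uniform in $p$. Let $\nu_p(x)$ be the $p$-adic valuation of $\Nc(x)$, and let $\sE=\sE_p$ be multiplication by the indicator function of $\{\nu_p=0\}$. We introduce three more operators on $L^2_0(Y)$:
\begin{itemize}
\item $\sA:=\sT^{(1)}+\dots+\sT^{(s)}$;
\item $\sB$ is the part of $\sT^{(s+1)}$ that comes from the sublattices $Q'\not\supseteq S_s$;
\item $\sD$ is multiplication by the indicator function of $\{J_s\subseteq pQ\}$.
\end{itemize}
On $Y$, the operator $\sD$ averages a function over its translates by the $p$-torsion points of the torus over $(M,Q)$.

These operators have the following properties.
\begin{itemize}
\item[(a)] If $f$ is supported on $\{\nu_p=v\}$, then $\sA f$ is supported on $\{\nu_p=v-1\}$ and $\sA^*f$ on $\{\nu_p=v+1\}$. Indeed, shrinking one of $V_1,\dots,V_s$ raises $\nu_p$ by one.
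\item[(b)] $\sD$ annihilates the functions supported on $\{\nu_p<\rho\}$, because $J_s\subseteq pQ$ implies $J_i\subseteq pS_i$ for all $i$.
\item[(c)] $\sE\sB=0$. Indeed, if $p\nmid[S_s:J_s]$, then a sublattice of index $p$ in $Q$ that contains $J_s$ also contains $S_s$.
\item[(d)] Every $\sX$ in the algebra generated by $\sA$, $\sA^*$ and $\sD$ satisfies
\begin{equation}\label{commutators}
[\sT_p',\sX]=[\sA,\sX],\qquad[\sT_p'^*,\sX]=[\sA^*,\sX],\qquad[\sT_p,\sX]=[\sA+\sB,\sX].
\end{equation}
\end{itemize}
To see (d), note that $\sT^{(0)}$ and its adjoint change only $V_0$, which is subject to no constraint because $\xi_0=0$. The operator $\sT^{(s+1)}-\sB$ sums over all $Q'\supseteq S_s$ of index $p$ in $Q$. This leaves $S_s$ unchanged, and the conditions defining $\sA$, $\sA^*$ and $\sD$ involve $Q$ only through $S_s$. Hence $\sT^{(0)}$, $\sT^{(0)*}$ and $\sT^{(s+1)}-\sB$ commute with $\sX$, and \eqref{commutators} follows from Lemma~\ref{lem:hecke}.

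The norm of $\sT_p$ may be as large as a power of $p$, but the operators on the right hand sides of \eqref{commutators} are uniformly bounded.

\begin{lemma}\label{lem:schur}
We have $\|\sA\|\leq n$ and $\|\sB\|\leq n$.
\end{lemma}

\begin{proof}
Let $J$ and $S$ be commensurable lattices of rank $r$. Let $\Xi(J,S)$ be the value, at their relative position, of the zonal spherical function of $\GL_r(\QQ_p)$ with Satake parameters $(1,\dots,1)$; see \cite[Ch.~V]{Ma}. This function is positive. Summing it over all sublattices of index $p$ of either argument multiplies it by $rp^{(r-1)/2}$, and the same holds for superlattices. For $1\leq i\leq s$, the moves defining $\sT^{(i)}$ fix $S_i$. Hence Schur's test with the weight $\Xi(J_i,S_i)$ gives $\|\sT^{(i)}\|\leq n_i$, and so $\|\sA\|\leq n$.

For $\sB$ we use the weight $\Xi(J_s,S_s)$ and write $r=n_s$. A move $Q\mapsto Q'$ fixes $J_s$ and replaces $S_s$ by its sublattice $S_s'=S_s\cap Q'$ of index $p$. Given $Q$ and $S_s'$, there are $p^{n-j-r}$ choices for $Q'$. Given $Q'$ and $S_s$, the lattice $Q=Q'+S_s$ is determined. Schur's test now yields
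\[\|\sB\|\leq p^{-(n-j-1)/2}\cdot p^{(n-j-r)/2}\cdot rp^{(r-1)/2}=r.\qedhere\]
\end{proof}

The next lemma replaces a function $F$, modulo the image of $\sT_p-a$, by a function that essentially lives on frequencies divisible by $p$.

\begin{lemma}\label{lem:key}
There is an operator $\sU_p$ on $L^2_0(Y)$ of norm $O(1)$ with the following properties. It preserves compactness of supports, and it commutes with multiplication by any bounded function of $(\nu_q)_{q\neq p}$. For $F\in L^2_0(Y)$ and $a\in\CC$, the function $\Phi:=F-(\sT_p-a)\sU_pF$ satisfies
\begin{equation}\label{keybounds}
\|\Phi\|\ll\|F\|+\|(\sT_p-a)F\|,\qquad\|\sE\Phi\|\ll p^{-1}\|F\|.
\end{equation}
If $F$ is supported in $\{d\leq d_0,\ \gamma\geq\gamma_0\}$, then $\Phi$ is supported in $\{d\leq pd_0,\ \gamma\geq p^{-n^2}\gamma_0\}$.
\end{lemma}

\begin{proof}
Put $\sD_0:=\sD$, and for $1\leq k\leq j$ define
\[\sD_k:=[\sD_{k-1},\sA^*],\qquad\sC_k:=(\ad\sA)^{k-1}(\sD_k),\qquad\sG_k:=[\sA,\sC_k].\]
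By Lemma~\ref{lem:schur}, these operators have norm $O(1)$. By (a), the operator $\sC_k$ raises $\nu_p$ by one, and $\sG_k$ preserves it. In particular $\sE\sC_k=0$, and $\sG_k$ commutes with $\sE$.

Let $f$ be supported on the chains with $\nu_p=0$ and a fixed value of $\rho$. Then $\sA f=0$, so that
\[\sG_kf=\sA^k\sD_kf=\sA^k\sum_{i=0}^k(-1)^i\binom ki(\sA^*)^i\sD(\sA^*)^{k-i}f.\]
By (a) and (b), this vanishes for $k<\rho$, and it equals $\sA^\rho\sD(\sA^*)^\rho f$ for $k=\rho$.

To evaluate the last expression, start from a chain $(J_1,\dots,J_s)$ with $\nu_p=0$ and apply $\rho$ moves, each of which shrinks one $J_i$ by index $p$. The only chain in the support of $\sD$ that can be reached is $(pJ_1,\dots,pJ_s)$, and this endpoint determines the starting point. Hence $\sA^\rho\sD(\sA^*)^\rho$ multiplies $f$ by $h^2\prod_{i=1}^sp^{-n_i(n_i-1)}$, where $h$ is the number of sequences of moves from $(J_i)$ to $(pJ_i)$.

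Such a sequence consists of a complete flag in each of the nested spaces $J_i/pJ_i\subseteq Q/pQ$, together with an order of the moves that preserves the inclusions. The order that first finishes $J_1$, then $J_2$, and so on, is admissible for all flags. In any other order, the first move of some $J_{i+1}$ precedes the last move of $J_i$. Then the hyperplane of the flag in $J_{i+1}/pJ_{i+1}$ must contain the line of the flag in $J_i/pJ_i$, which happens for a proportion $O(1/p)$ of the flags. Thus $h=(1+O(1/p))\prod_ip^{n_i(n_i-1)/2}$, and we conclude that
\begin{equation}\label{vacuum}
\sG_kf=0\quad(k<\rho),\qquad\|f-\sG_\rho f\|\ll p^{-1}\|f\|.
\end{equation}

Now define
\[F_1:=F,\qquad F_{k+1}:=(1-\sG_k)F_k,\qquad\sU_pF:=\sum_{k=1}^j\sC_kF_k.\]
Then $\|\sU_p\|\ll1$, and none of the moves involved changes $\nu_q$ for $q\neq p$. We have $F=F_{j+1}+\sum_k\sG_kF_k$, and \eqref{commutators} gives $\sG_k=[\sT_p-a,\sC_k]-[\sB,\sC_k]$. Consequently,
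\begin{equation}\label{Phi}
\Phi=F_{j+1}-\sum_{k=1}^j\Bigl(\sC_k(\sT_p-a)F_k+[\sB,\sC_k]F_k\Bigr).
\end{equation}
By \eqref{commutators} and Lemma~\ref{lem:schur}, the commutators $[\sT_p,\sG_k]$ have norm $O(1)$. Hence $\|(\sT_p-a)F_k\|\ll\|F\|+\|(\sT_p-a)F\|$, and the first bound in \eqref{keybounds} follows. Since $\sE\sC_k=0$ and $\sE\sB=0$, the identity \eqref{Phi} also gives
\[\sE\Phi=\sE F_{j+1}=(1-\sG_j)\cdots(1-\sG_1)\sE F.\]
We split $\sE F$ according to the value of $\rho\in\{1,\dots,j\}$ and apply \eqref{vacuum}. This proves the second bound.

It remains to locate the supports. By \eqref{commutators}, we may replace $\sA$ and $\sA^*$ by $\sT_p'$ and $\sT_p'^*$ in the definitions of $\sD_k$, $\sC_k$ and $\sG_k$. This expresses $\sU_p$ as a linear combination of words in $\sT_p'$, $\sT_p'^*$ and $\sD$, each of which preserves compactness of supports. In every word, the letters $\sT_p'$ and $\sT_p'^*$ together occur fewer than $j(j+1)\leq n^2$ times, and $\sT_p'^*$ occurs exactly once more than $\sT_p'$.

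On the support of a function, $\sT_p'$ replaces $M$ by a superlattice of index $p$, while $\sT_p'^*$ replaces it by a sublattice of index $p$, and $\sD$ leaves it unchanged. None of the three changes $Q$. Hence $\sU_p$ multiplies $d$ by $p^{1-j/n}$. The final application of $\sT_p$ enlarges either $M$ or $Q$ by index $p$, so it multiplies $d$ by at most $p^{j/n}$. Each of the at most $n^2$ moves divides $\gamma$ by at most $p$.
\end{proof}

\section{Proof of Theorem~\ref{thm1}}

\subsection{Very large heights}
We begin by showing that
\begin{equation}\label{rapid}
\int_{\alpha\geq H}|\phi|^2\ll H^{-2},\qquad H\geq T^{n^2}.
\end{equation}
We may assume that $H$ is large. Apply \eqref{alphab} and Lemma~\ref{lem:reduction} with $b=H^{1/n^2}$. Then every $\Lambda$ with $\alpha(\Lambda)\geq H$ comes from a pair $(\Lambda,M)$ in some $Y_j$ with $\gamma\gg H^{2/n^2}$, and for each $j$ these pairs inject into $X$. On the torus over $(M,Q)$, the function $\phi$ has mean zero by cuspidality, and every nonzero frequency $\xi_0\in\Hom(M,Q)$ has norm at least $\gamma$. Parseval's identity on these tori gives
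\[\int_{\alpha\geq H}|\phi|^2\ll_AH^{-4A/n^2}\|\nabla^A\phi\|^2\ll_A\bigl(TH^{-2/n^2}\bigr)^{2A}.\]
The choice $A=n^2$ yields \eqref{rapid}. This already proves Theorem~\ref{thm1} for bounded $T$.

\subsection{The amplification step}
Fix $0<\eta<1/n$. In the rest of this section, implied constants may depend on $\eta$, and $T$ is large in terms of $n$ and $\eta$. Put
\[P:=T^\eta,\qquad b:=P^{n^2+1},\qquad I(H):=\int_{\alpha_b\geq H}|\phi|^2.\]
We claim that there is a constant $0<c<1$ such that
\begin{equation}\label{recursion}
I(H)\ll T^\eps P^{-1}I(cH/P)+T^{-n^2},\qquad H>1.
\end{equation}

For $1\leq j\leq n-1$, let $\Omega_j\subset Y_j$ be the set of pairs which, when scaled so that $|\Lambda|=1$, satisfy
\[d\leq H^{-1}b^{-j(n-j)},\qquad\gamma\geq b,\qquad m_1(M)\geq T^{-n^2}.\]
On this set $m_1(\Lambda)=m_1(M)$, so it is relatively compact. By Lemma~\ref{lem:reduction}, a lattice with $\alpha_b\geq H$ either lies in the image of some $\Omega_j$ or satisfies $\alpha>T^{n^2}$. In view of \eqref{rapid}, it suffices to fix $j$ and to prove that $F_0:=\phi\cdot1_{\Omega_j}$ satisfies
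\begin{equation}\label{goal}
\|F_0\|^2\ll T^\eps P^{-1}I(cH/P).
\end{equation}

The conditions defining $\Omega_j$ involve only $(M,Q)$, so $F_0\in L^2_0(Y)$ by cuspidality. The function $F:=\sR\sK F_0$ lies in $L^2_0(Y)$ as well, and it is smooth, compactly supported and rotation-invariant. By \eqref{smoothing} and the choice of $\sK$ and $\sR$,
\begin{equation}\label{Fbounds}
|\langle F,\phi\rangle|\gg\|F_0\|^2,\qquad\|F\|\ll\|F_0\|,\qquad\|\nabla F\|\ll T\|F_0\|.
\end{equation}
On the support of a function, $\sK$ and $\sR$ change $d$, $\gamma$ and $m_1(\Lambda)$ only by bounded factors. In particular, Lemma~\ref{lem:frequency} applies to $F$.

Let $\Pc$ be the set of primes in $[P,2P]$, and put
\[\Phi_p:=F-(\sT_p-a_p)\sU_pF,\qquad\Phi:=\frac1{\#\Pc}\sum_{p\in\Pc}\Phi_p.\]
Since $\sU_pF$ has compact support and $\sT_p^*\phi=\overline{a_p}\phi$, we have $\langle\Phi,\phi\rangle=\langle F,\phi\rangle$. By Lemma~\ref{lem:key}, the support of $\Phi$ satisfies $\gamma\gg P$ and $d\ll PH^{-1}b^{-j(n-j)}$. By Lemma~\ref{lem:reduction}, it injects into $\{\alpha_b\geq cH/P\}\subseteq X$ for a suitable $c$. Now \eqref{Fbounds} and the Cauchy--Schwarz inequality give
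\begin{equation}\label{CS}
\|F_0\|^4\ll\|\Phi\|^2\,I(cH/P).
\end{equation}

\subsection{The norm of the amplified function}
The functions $\sK F_0$, $F$ and $\sT_pF$ for $p\in\Pc$ are supported in $\{\gamma>1\}$, so their norms can be computed on $X$. By Lemma~\ref{lem:spectral} applied to $\sK F_0$, together with \eqref{smoothing} and \eqref{keybounds},
\begin{equation}\label{diagonal}
\sum_{p\in\Pc}\|\Phi_p\|^2\ll T^\eps P\|F_0\|^2.
\end{equation}

For a chain $x$, let $\omega(x)$ be the number of $p\in\Pc$ dividing $\Nc(x)$, and put $w:=c_n/\eta$. If $\omega>w$, then $\Nc>T^{c_n}$. Hence Lemma~\ref{lem:frequency} and \eqref{Fbounds} show that $\|1_{\omega>w}\hat F\|\ll T^{-2}\|F_0\|$. The operator $F\mapsto\Phi_p$ trivially has norm $O(P^n)$, and it commutes with bounded functions of $(\nu_q)_{q\neq p}$. A chain with $\omega>w+1$ has more than $w$ primes $q\neq p$ in $\Pc$ with $\nu_q>0$. Therefore
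\[\|1_{\omega>w+1}\hat\Phi_p\|\ll P^nT^{-2}\|F_0\|\leq P^{-1}\|F_0\|.\]
By \eqref{keybounds}, the same bound holds for $\|\sE_p\Phi_p\|$.

At a chain with $\omega\leq w+1$, at most $w+1$ of the functions $(1-\sE_p)\hat\Phi_p$ are nonzero. Applying the Cauchy--Schwarz inequality pointwise and then \eqref{diagonal}, we obtain
\[\|\Phi\|^2\ll P^{-2}\|F_0\|^2+\frac{w+1}{(\#\Pc)^2}\sum_{p\in\Pc}\|\Phi_p\|^2\ll T^{2\eps}P^{-1}\|F_0\|^2.\]
Inserting this into \eqref{CS} and renaming $\eps$, we get \eqref{goal}, and with it \eqref{recursion}.

\subsection{Conclusion}
Let $1<H\leq T^{n^2}$, and let $l$ be the least integer with $(c/P)^lH\leq1$. Then $l\leq n^2/\eta+1$. We apply \eqref{recursion} $l$ times and use the trivial bound $I\leq1$ at the end. This gives $I(H)\ll T^{l\eps}/H$. As $\eps$ is arbitrary and $l$ is bounded in terms of $n$ and $\eta$, we have
\[I(H)\ll T^\eta/H,\qquad0<H\leq T^{n^2},\]
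the range $H\leq1$ being trivial. By \eqref{alphab}, it follows that
\[\int_{\alpha\geq H}|\phi|^2\leq I\bigl(Hb^{-n^2/4}\bigr)\ll T^{n^4\eta}/H,\qquad1\leq H\leq T^{n^2}.\]
We multiply by $H$ and sum over the powers of two, using \eqref{rapid} for $H>T^{n^2}$. Since $\eta$ can be taken arbitrarily small, this establishes \eqref{thm1bound}.

\section{Proof of Theorem~\ref{thm2}}

\subsection{Locating the Whittaker function}
Let $U\subset\GL_n$ be the group of upper-triangular unipotent matrices, and let
\[W(g):=\int_{U(\ZZ)\bs U(\RR)}\phi(ug)\,e(-u_{1,2}-\dots-u_{n-1,n})\,du\]
be the first Whittaker coefficient of $\phi$. We write $t=\diag(t_1,\dots,t_n)$ for a positive diagonal matrix of determinant one, and $d^*t$ for the Haar measure multiplied by $\prod_{i<l}t_l/t_i$. Put
\[\Psi(s):=\int|W(t)|^2\,t_1^{ns}\,d^*t.\]

We use two classical facts about this integral. The Rankin--Selberg method (see \cite[Section~4]{JS} or \cite[Section~12.1]{Go}) shows that $L(1,\phi,\Ad)\Psi(1)$ equals $\|\phi\|^2=1$ times a positive constant depending only on $n$. Stade's formula (\cite[Thm.~1.1]{St}, see \cite[Section~2.3]{BHM2} for the present parametrization) states for large $\Re s$ that
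\begin{equation}\label{stade}
\Psi(s)=\frac{c_\phi}{\Gamma_\RR(ns)}\prod_{i,l=1}^n\Gamma_\RR(s+\mu_i-\mu_l),\qquad\Gamma_\RR(s):=\pi^{-s/2}\Gamma(s/2),
\end{equation}
with $c_\phi$ independent of $s$. Both facts are usually stated with $t_n^{-1}$ in place of $t_1$. Our versions follow by applying them to the dual form.

The integrand of $\Psi(s)$ is nonnegative for real $s$. By Landau's lemma and \eqref{LRS}, the integral converges and \eqref{stade} holds for $\Re s>2\theta$. Consider the probability measure
\[d\mathfrak m(t):=\Psi(1)^{-1}|W(t)|^2\,t_1^n\,d^*t.\]
For $\sigma=\pm1/(n^2+1)$, Stirling's formula gives
\begin{equation}\label{moment1}
\int t_1^{n\sigma}\,d\mathfrak m(t)=\frac{\Psi(1+\sigma)}{\Psi(1)}\asymp C_\phi^{\sigma/2}.
\end{equation}

Next, $\Psi(1)^{1/2}$ is the $L^2$-norm of $W$ on $U(\RR)\RR_{>0}\bs\GL_n(\RR)$ with respect to the weight $t_1^n$ in Iwasawa coordinates. Right translations near the identity are uniformly bounded for this norm, so \eqref{smoothing} holds for it too. As $W$ has the same $\sK$-eigenvalue as $\phi$, the weighted norm of $\nabla W$ is $\ll T\Psi(1)^{1/2}$. On the other hand, the derivative of $W$ at $t$ along the $i$-th simple root vector has absolute value $2\pi(t_i/t_{i+1})|W(t)|$. Hence
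\begin{equation}\label{moment2}
\int(t_i/t_{i+1})^2\,d\mathfrak m(t)\ll T^2,\qquad1\leq i\leq n-1.
\end{equation}

Put $R:=C_\phi^{-1/(2n)}\leq1$. By \eqref{moment1}, \eqref{moment2} and Markov's inequality, the compact set
\[\Bc:=\{t:\ A^{-1}\leq Rt_1\leq A,\ \ t_i/t_{i+1}\leq AT\ \text{for}\ 1\leq i\leq n-1\}\]
satisfies $\mathfrak m(\Bc)\geq1/2$ for a sufficiently large constant $A=A(n)$. Therefore
\begin{equation}\label{lower}
\int_\Bc|W(t)|^2\,d^*t\gg R^n\Psi(1)\gg\frac{C_\phi^{-1/2}}{L(1,\phi,\Ad)}.
\end{equation}

\subsection{Counting short vectors}
We take $j=n-1$. Consider the chains of length $n-1$ in which $V_0=\{0\}$, the lattices $V_1,\dots,V_n$ have rank one and covolumes $t_n,\dots,t_1$ for some $t\in\Bc$, and $\xi_1,\dots,\xi_{n-1}$ are isomorphisms. On these chains, \eqref{Fhat} gives $|\hat\phi|^2=\delta(V)|W(t)|^2$. Let $\Omega\subset Y_{n-1}$ be the compact set of pairs $(\Lambda,M)$ that occur in their fibres. Then $\phi$ and $\phi\cdot1_\Omega$ have the same transform on these chains, and Lemma~\ref{lem:parseval} yields
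\begin{equation}\label{bessel}
\int_\Bc|W(t)|^2\,d^*t\ll\int_\Omega|\phi|^2=\int_X|\phi(\Lambda)|^2\,\#\{M:(\Lambda,M)\in\Omega\}\,d\Lambda.
\end{equation}

Let $(\Lambda,M)\in\Omega$ with $|\Lambda|=1$. Then $M$ is the kernel of a vector of $\Lambda^*$ of length $|M|=1/t_1\ll R$. Moreover, $\Lambda^*$ has a complete flag whose successive quotients have covolumes $1/t_1,\dots,1/t_n$, and $1/t_i\ll RT^{i-1}$. Hence the minima $m_i:=m_i(\Lambda^*)$ satisfy $m_i\ll RT^{i-1}$. By duality and \eqref{minima}, we also have
\[\alpha(\Lambda)=\alpha(\Lambda^*)\geq\prod_{i=1}^n\max(1,1/m_i).\]
The last estimate in \eqref{minima} now shows, for any $0\leq k\leq n$, that
\begin{equation}\label{count}
\frac{\#\{M:(\Lambda,M)\in\Omega\}}{\alpha(\Lambda)}\ll\prod_{i=1}^n\frac{\max(m_i,R)}{\max(m_i,1)}\leq\prod_{i=1}^k\max(m_i,R)\ll R^kT^{k(k-1)/2}.
\end{equation}

\subsection{Conclusion}
We combine \eqref{lower}, \eqref{bessel} and \eqref{count} with Theorem~\ref{thm1} to obtain
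\[\frac{C_\phi^{-1/2}}{L(1,\phi,\Ad)}\ll R^kT^{k(k-1)/2}\int_X\alpha\,|\phi|^2\ll C_\phi^{-\frac k{2n}}\lambda_\phi^{\frac{k(k-1)}4+\eps}.\]
This is the assertion of Theorem~\ref{thm2}.

\section{Proof of Theorem~\ref{thm3}}

Inserting \eqref{conductor} into \eqref{thm2bound}, we obtain
\[L(1,\phi,\Ad)\gg\lambda_\phi^{-\frac{(n-1)(n-k)+k(k-1)}4-\eps}=\lambda_\phi^{-\frac{n(n-1)-k(n-k)}4-\eps}.\]
The choice $k=\lfloor n/2\rfloor$ gives \eqref{thm3bound}. In generic position we have $C_\phi\asymp\lambda_\phi^{n(n-1)/2}$, and \eqref{generic} follows because
\[\frac{2\kappa_n}{n(n-1)}=\frac12-\frac{\lfloor n^2/4\rfloor}{2n(n-1)}<\frac38.\]

Finally, put $f(s):=\frac{s-1}{s+1}L(s,\phi\times\tilde\phi)$. The convexity bound \cite[Lemma~3.2]{HT} states that $f'(\sigma)\ll C_\phi^{(1-\sigma)/2+\eps}$ for $0\leq\sigma\leq1$. Every real zero $\beta$ lies below $1$, and we may assume that $1-\eps<\beta<1$. By the mean value theorem,
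\[L(1,\phi,\Ad)=2\bigl(f(1)-f(\beta)\bigr)\ll(1-\beta)\,C_\phi^{2\eps}.\]
The lower bound for $1-\beta$ now follows from \eqref{thm3bound} and \eqref{conductor}.

\begin{thebibliography}{BHM2}

\bibitem[BHM1]{BHM1} V. Blomer, G. Harcos, P. Maga, \emph{On the global sup-norm of $\GL(3)$ cusp forms}, Israel J. Math. \textbf{229} (2019), 357--379.

\bibitem[BHM2]{BHM2} V. Blomer, G. Harcos, P. Maga, \emph{Analytic properties of spherical cusp forms on $\GL(n)$}, J. Anal. Math. \textbf{140} (2020), 483--510.

\bibitem[Br]{Br} F. Brumley, \emph{Effective multiplicity one on $\GL_N$ and narrow zero-free regions for Rankin--Selberg $L$-functions}, Amer. J. Math. \textbf{128} (2006), 1455--1474.

\bibitem[BT]{BT} F. Brumley, N. Templier, \emph{Large values of cusp forms on $\GL_n$}, Selecta Math. (N.S.) \textbf{26} (2020), Paper No.~63.

\bibitem[Ca]{Ca} J. W. S. Cassels, \emph{An introduction to the geometry of numbers}, Springer, Berlin, 1959.

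\bibitem[EMM]{EMM} A. Eskin, G. Margulis, S. Mozes, \emph{Upper bounds and asymptotics in a quantitative version of the Oppenheim conjecture}, Ann. of Math. (2) \textbf{147} (1998), 93--141.

\bibitem[FS]{FS} A. de Faveri, Z. Shem-Tov, \emph{Non-escape of mass for arithmetic quantum limits on hyperbolic $4$-manifolds}, arXiv:2405.04221.

\bibitem[Ga]{Ga} W. T. Gan, \emph{Triality and adjoint lifting for $\GL(3)$}, arXiv:2512.08307.

\bibitem[Go]{Go} D. Goldfeld, \emph{Automorphic forms and $L$-functions for the group $\GL(n,\RR)$}, Cambridge University Press, Cambridge, 2006.

\bibitem[HT]{HT} G. Harcos, J. Thorner, \emph{A new zero-free region for Rankin--Selberg $L$-functions}, arXiv:2303.16889.

\bibitem[HL]{HL} J. Hoffstein, P. Lockhart, \emph{Coefficients of Maass forms and the Siegel zero}, with an appendix by D. Goldfeld, J. Hoffstein and D. Lieman, Ann. of Math. (2) \textbf{140} (1994), 161--181.

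\bibitem[JS]{JS} H. Jacquet, J. A. Shalika, \emph{On Euler products and the classification of automorphic representations I}, Amer. J. Math. \textbf{103} (1981), 499--558.

\bibitem[Li]{Li} X. Li, \emph{Upper bounds on $L$-functions at the edge of the critical strip}, Int. Math. Res. Not. IMRN (2010), no.~4, 727--755.

\bibitem[LV]{LV} E. Lindenstrauss, A. Venkatesh, \emph{Existence and Weyl's law for spherical cusp forms}, Geom. Funct. Anal. \textbf{17} (2007), 220--251.

\bibitem[LRS]{LRS} W. Luo, Z. Rudnick, P. Sarnak, \emph{On the generalized Ramanujan conjecture for $\GL(n)$}, Proc. Sympos. Pure Math. \textbf{66}, Part~2, Amer. Math. Soc., 1999, 301--310.

\bibitem[Ma]{Ma} I. G. Macdonald, \emph{Symmetric functions and Hall polynomials}, 2nd ed., Oxford University Press, Oxford, 1995.

\bibitem[MW1]{MW1} C. M{\oe}glin, J.-L. Waldspurger, \emph{Le spectre r\'esiduel de $\GL(n)$}, Ann. Sci. \'Ecole Norm. Sup. (4) \textbf{22} (1989), 605--674.

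\bibitem[MW2]{MW2} C. M{\oe}glin, J.-L. Waldspurger, \emph{Spectral decomposition and Eisenstein series}, Cambridge University Press, Cambridge, 1995.

\bibitem[So]{So} K. Soundararajan, \emph{Quantum unique ergodicity for $\SL_2(\ZZ)\bs\mathbb{H}$}, Ann. of Math. (2) \textbf{172} (2010), 1529--1538.

\bibitem[St]{St} E. Stade, \emph{Archimedean $L$-factors on $\GL(n)\times\GL(n)$ and generalized Barnes integrals}, Israel J. Math. \textbf{127} (2002), 201--219.

\bibitem[Th]{Th} J. Thorner, \emph{Power sums and Siegel-type zero-free regions for $L$-functions}, arXiv:2608.12257.

\bibitem[Tw]{Tw} \emph{Twisted endoscopy and triality}, preprint, arXiv:2612.41383.

\end{thebibliography}

\end{document}
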